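# Counterexamples to the strong Ramadanov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The strong Ramadanov conjecture asserts that a bounded strictly pseudoconvex domain in $\mathbb C^N$ whose Cheng–Yau solution is smooth up to the boundary has locally spherical boundary. We disprove it for every $N\ge4$. We also disprove the conjecture that every compact obstruction flat CR three-manifold is locally spherical. Finally, we give a non-spherical domain in $\mathbb C^3$ whose invariant Szegő kernel has no logarithmic term.

## 1. Introduction

Let $\Omega\subset\mathbb C^N$, $N\ge2$, be a smoothly bounded strictly pseudoconvex domain. Its complete Kähler–Einstein metric [CY] has potential $-\log u$, where $u>0$ solves Fefferman's equation
$$J(u):=(-1)^N\det\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix}=1,\qquad u|_{\partial\Omega}=0 .$$
In general $u$ has logarithmic singularities at the boundary [LM]. They disappear exactly when a local CR invariant $\mathcal O$, the *obstruction function*, vanishes [Gr]. The boundary is then called *obstruction flat*. Equivalently, it is a critical point of the total $Q$-prime curvature [HMM].

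Locally spherical hypersurfaces are obstruction flat. The converse fails locally [Gr], but it has been conjectured in two global forms.

**Conjecture 1** (strong Ramadanov conjecture; see [GKLS]). If a smoothly bounded strictly pseudoconvex domain in $\mathbb C^N$ has obstruction flat boundary, then its boundary is locally spherical.

**Conjecture 2** (see [EXX1, §1]). Every compact, obstruction flat, strictly pseudoconvex CR three-manifold is locally spherical.

### Previous results

Ebenfelt [Eb] proved Conjecture 2 in the presence of a transverse symmetry. Curry and Ebenfelt extended this to arbitrary infinitesimal symmetries [CE1] and to approximate ones [CE2]. They also proved it for all small deformations of the standard $S^3$ [CE3]. Gregorovič, Kossovskiy, Li and Shi [GKLS] proved Conjecture 1 for real ellipsoids in $\mathbb C^2$. Hirachi has announced it for domains close to the ball when $N\ge3$; see [EXX1].

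In the other direction, Takeuchi [Ta] showed that Sasakian $\eta$-Einstein manifolds are obstruction flat. Ebenfelt, Xiao and Xu [EXX1] showed the same for circle bundles over Kähler manifolds with constant Ricci eigenvalues. These results give compact non-spherical examples of dimension at least five in complex manifolds, but none bounding a domain in $\mathbb C^N$. Similarly, the non-spherical examples of Engliš and Zhang [EZ] with logarithm-free Szegő kernel are disc bundles over compact manifolds.

### New results

**Theorem A.** *There is an integer $g_0$ with the following property. Let $N\ge4$, and let $\Sigma$ be a compact Riemann surface of genus $g\ge g_0$. Then there is a smoothly bounded strictly pseudoconvex domain $\Omega\subset\mathbb C^N$, homotopy equivalent to $\Sigma$, whose Cheng–Yau solution lies in $C^\infty(\overline\Omega)$ and whose boundary is not locally spherical. For $N=4$ the boundary is real-analytic and has no spherical open subset.*

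**Theorem B.** *Let $\Sigma$ have genus $g\ge3$, and let $L$ be a generic holomorphic line bundle on $\Sigma$ of degree $d$, where $1\le d\le g-2$. The standard spherical CR structure on the unit circle bundle of $L^{-1}$ is a $C^\infty$ limit of smooth, embeddable, strictly pseudoconvex CR structures that are obstruction flat and not locally spherical.*

Thus Conjecture 1 is false for all $N\ge4$, and Conjecture 2 is false. A separate, short computation disproves the Szegő version of Ramadanov's conjecture in $\mathbb C^3$.

**Theorem C.** *There is a bounded, simply connected, strictly pseudoconvex domain in $\mathbb C^3$, with real-analytic boundary that is not locally spherical, whose Szegő kernel for Fefferman's surface measure has no logarithmic term. Its Bergman kernel does have a logarithmic term.*

The last assertion should be compared with [EXX2, Conjecture 4.12]. We do not settle Conjecture 1 for $N=2,3$ or for contractible domains, nor Ramadanov's original conjecture on the Bergman kernel.

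### Method

For Theorem A we start from the quotient of the ball $\mathbb B^4$ by a surface group in $SO(1,2)$, a spherical example of the kind studied in [BS]. It is a ball bundle in a trivial rank two bundle over a Stein surface. We replace the trivial bundle by $L\oplus L^{-1}$, where $L$ has degree one. This twist prevents sphericity, but it is locally small when the genus is large. The twisted bundle is still topologically trivial, which allows an embedding in $\mathbb C^4$. Symmetry makes the twelfth order equation $\mathcal O=0$ elliptic, and we solve it using a factorization of its linearization in the spirit of [Ta].

For Theorem B we deform through one-sided Fourier series, which are fillable by an observation going back to [Bl, Ep]. We first make $\mathcal O$ constant. The constant is governed by the second variation of $\int\mathcal O$, which is the source of rigidity for $S^3$ in [CE3]. On our circle bundles this quadratic form is indefinite.

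Sections 3, 4 and 5 are independent of one another, and each has its own notation.

## 2. The obstruction function

Let $Y$ be a complex $N$-manifold with a nowhere zero holomorphic $N$-form $\nu$. We compute $J$ in coordinates for which $\nu=dz_1\wedge\dots\wedge dz_N$. Let $M\subset Y$ be a strictly pseudoconvex hypersurface. Defining functions are taken positive on the pseudoconvex side.

Fefferman's algorithm [Fe] turns any defining function into one satisfying
$$J(u)=1+\mathcal O\,u^{N+1}.\tag{2.1}$$
The algorithm depends smoothly on parameters and leaves exact solutions of $J=1$ unchanged. The function $\mathcal O|_M$ depends only on $M$ and $|\nu|^2$, and its vanishing depends only on the CR structure. We use three facts.

**(F1)** For a smoothly bounded strictly pseudoconvex domain in $\mathbb C^N$, the Cheng–Yau solution is a smooth defining function if and only if $\mathcal O=0$ on the boundary [LM, Gr].

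**(F2)** The value of $\mathcal O$ at a point is a real-analytic function of the $(2N+4)$-jet of $M$.

Indeed, the algorithm gives an analytic function of some finite jet. After a quadratic change of coordinates, $M$ is $2\operatorname{Re}z_N=|z'|^2+F$, where $F$ has weighted order at least three, with weight one for $z'$ and two for $z_N$. Then $\mathcal O(0)$ is a polynomial in the Taylor coefficients of $F$. By dilation, it is homogeneous of weight $2N+2$ when a coefficient of weighted degree $j$ is given weight $j-2$. So only $j\le2N+4$ occurs.

**(F3)** If $M$ is compact and $E$ is a holomorphic vector field near $M$, then
$$\int_M\mathcal O\cdot(\operatorname{Re}E)u\;\,d^cu\wedge(dd^cu)^{N-1}=0 .$$

Indeed, by [HMM, Theorem 1.2], the first variation of the total $Q$-prime curvature is a nonzero constant times $\int_M\mathcal O\,\dot u\;d^cu\wedge(dd^cu)^{N-1}$. The total $Q$-prime curvature is a CR invariant [Ma], so it is constant along the flow of $\operatorname{Re}E$.

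## 3. Proof of Theorem A

### 3.1. A family of hypersurfaces

Let $\mathbb H$ be the upper half-plane, and put
$$\Xi=\{(\zeta_1,\zeta_2):\operatorname{Im}\zeta_1>0>\operatorname{Im}\zeta_2\},\qquad y=\operatorname{Im}\zeta_1 .$$
On $\Xi\times\mathbb C^2$, with coordinates $(\zeta,w)$, we use
$$\nu=c_0(\zeta_1-\zeta_2)^{-2}\,d\zeta_1\wedge d\zeta_2\wedge dw_1\wedge dw_2 ,$$
where the constant $c_0$ is fixed below. For a real parameter $b$, define
$$W=(W_0,W_1,W_2)=\Big(\sqrt2\,\frac{\zeta_2-\bar\zeta_1}{\zeta_2-\zeta_1},\;y^{b/2}w_1,\;y^{-b/2}w_2\Big).$$
Then $(\zeta_1,W)$ is a real-analytic diffeomorphism onto $\mathbb H\times\{|W_0|^2<2\}$. Set
$$x=1-|W_0|^2=\frac{8\operatorname{Im}\zeta_1\,|\operatorname{Im}\zeta_2|}{|\zeta_1-\zeta_2|^2}-1\in(-1,1].\tag{3.1}$$

Let $G_b$ be the group of maps
$$(\zeta,w)\mapsto\big(\gamma\zeta_1,\ \gamma\zeta_2,\ e^{i\alpha_1}\gamma'(\zeta_1)^{-b/2}w_1,\ e^{i\alpha_2}\gamma'(\zeta_1)^{b/2}w_2\big),$$
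where $\gamma\in PSL(2,\mathbb R)$ and $\alpha_1,\alpha_2\in\mathbb R$. It preserves $|\nu|^2$ and each $|W_j|$. The maps with $\gamma$ affine, $\alpha_j=0$ and positive powers of $\gamma'$ preserve $W$ itself and act transitively on $\mathbb H$. The stabilizer of a fibre $\{\zeta_1=\text{const}\}$ acts on $W$ as the standard torus $\mathbb T^3$.

For a small real function $f$ on the unit sphere $S^5\subset\mathbb C^3$, let
$$M(b,f)=\{|W|^2=e^{f(W/|W|)}\}\cong\mathbb H\times S^5 .$$

The hypersurface $M_0=M(0,0)=\{|w|^2=x\}$ is spherical. To see this, write $z\cdot z'=z_0z_0'-z_1z_1'-z_2z_2'$ on $\mathbb C^3$, and put
$$z(\zeta)=\frac{i}{\zeta_1-\zeta_2}\,(1+\zeta_1\zeta_2,\ 1-\zeta_1\zeta_2,\ \zeta_1+\zeta_2).$$
Then $z\cdot z=1$ and $z\cdot\bar z=x$. So the local biholomorphism $(\zeta,w)\mapsto[z(\zeta):w]\in\mathbb P^4$ maps $M_0$ into the sphere $\{z\cdot\bar z=|w|^2\}$.

Contract the standard $5$-form of $\mathbb C^5$ with the Euler field and pull it back by $(z(\zeta),w)$. By $PSL(2,\mathbb C)$-invariance, the result is a constant multiple of $\nu$. We choose $c_0$ so that it equals $\nu$.

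For small $(b,f)$, the hypersurface $M(b,f)$ is strictly pseudoconvex. Its obstruction function is invariant under the affine maps above, so it is a function on $S^5$. Put
$$\Phi(b,f)=-(5!)^2\,\mathcal O_{M(b,f)} .$$
By (F2), $\Phi$ is a nonlinear differential operator on $S^5$ of order at most $12$, real-analytic in all its arguments. It takes $\mathbb T^3$-invariant functions to invariant functions, and $\Phi(0,0)=0$. Fix $0<\alpha<1$, and let $C^{k,\alpha}_{\rm inv}$ denote the Hölder spaces of real invariant functions. We study
$$P=\partial_f\Phi(0,0):C^{12,\alpha}_{\rm inv}\to C^{0,\alpha}_{\rm inv}.$$

### 3.2. The linearization

On $\mathbb C^5$, with coordinates $(z,w)$, put
$$p=|z\cdot z|,\qquad s=z\cdot\bar z,\qquad\tau=|w|^2,\qquad\varrho=s-\tau .$$
Let $\Box=\Box_z-\Box_w$, where $\Box_z=\partial_z\cdot\partial_{\bar z}$ and $\Box_w=\sum\partial_{w_j}\partial_{\bar w_j}$. Say that $F$ has *degree* $m$ if $F(\lambda z,\lambda w)=|\lambda|^{2m}F(z,w)$. For such $F$,
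$$\Box(\varrho^jF)=\varrho^j\Box F+j(j+4+2m)\varrho^{j-1}F.\tag{3.2}$$
We regard functions of $(\zeta,w)$ as functions of degree zero. In particular $x=s/p$.

The following lemma is a special case of the known relation between $\mathcal O$ and the CR invariant powers of the sub-Laplacian [GG, HMM].

**Lemma 3.1.** *If $F$ has degree one and equals $pf$ on $\{\varrho=0\}$, then $Pf=p^5\,\Box^6F$ on $\{\varrho=0\}$.*

*Proof.* For $H$ of degree zero, (3.2) gives by induction
$$\Box^k(\varrho H)=\varrho\,\Box^kH+k(6-k)\Box^{k-1}H .$$
Hence $\Box^6F|_{\varrho=0}$ depends only on $F|_{\varrho=0}$.

By our choice of $\nu$, $J(u)$ is the determinant of the complex Hessian of $pu$ on $\mathbb C^5$. In particular $u_0=x-|w|^2$, for which $pu_0=\varrho$, solves $J=1$ exactly.

Let $u_t$ satisfy (2.1) for $M(0,tf)$, with this $u_0$. Then $\dot u=f$ on $M_0$, and differentiating (2.1) gives
$$\Box(p\dot u)=\dot{\mathcal O}\,p^{-5}\varrho^5 .$$
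Apply $\Box^5$ and use (3.2) with $m=-5$. Since $\prod_{j=1}^5j(j-6)=-(5!)^2$, the lemma follows. ∎

Let $V_0,V_1,V_2$ be the generators of the $\mathbb T^3$-action on $S^5$.

**Lemma 3.2.** *The operator $\widehat P=P+\sum V_j^{12}$ is elliptic on $S^5$, with positive principal symbol. On invariant functions, $P$ is Fredholm of index zero and its kernel consists of smooth functions.*

*Proof.* Let $\xi\neq0$ be a covector on $S^5$, and let $\tilde\xi$ be its pullback to $M_0$. By Lemma 3.1, the principal symbol of $P$ at $\xi$ is a positive multiple of the twelfth power of the Levi norm of $\tilde\xi$ restricted to the contact distribution.

Suppose the symbol of $\widehat P$ vanishes at $\xi$. Then $\tilde\xi$ is a nonzero multiple of the contact form $\theta=d^cu_0$, and it annihilates the $G_0$-orbit. On the rotation field of $w_j$, the form $\theta$ is a nonzero multiple of $|w_j|^2$. Hence $w=0$. But then the orbit is $M_0\cap\{w=0\}$, which is locally the standard $S^3$, and $\theta$ does not annihilate its tangent space. This contradiction proves ellipticity.

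The average of $\widehat P$ over $\mathbb T^3$ is an invariant elliptic operator with positive symbol, equal to $P$ on invariant functions. It is linearly homotopic, through such operators, to the sixth power of the Laplacian. This gives the remaining assertions. ∎

### 3.3. The kernel

**Proposition 3.3.** *The kernel of $P$ on invariant functions is $\mathcal K=\operatorname{span}(|W_1|^2,|W_2|^2)$.*

*Proof.* Taking $F=|w_j|^2$ in Lemma 3.1 shows $\mathcal K\subset\ker P$.

The operator $P$ commutes with the action of $U(2)$ on $w$. For each $l\ge0$ there is, up to scale, one $\mathbb T^2$-invariant harmonic polynomial $H_l$ of bidegree $(l,l)$ on $\mathbb C^2$. We take $H_0=1$ and $H_1=|w_1|^2-|w_2|^2$. The $U(2)$-isotypic components of a smooth invariant function have the form
$$f=k(x)H_l(W_1,W_2),\qquad k\in C^\infty[0,1].$$
It suffices to treat such $f$.

*Step 1: factorization.* Over $0<x<1$ we may take
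$$F=\tau^{1-l}H_l(w)\,h(x),\qquad h=x^{l-1}k .$$
Write $\vartheta=x\,d/dx$ and
$$\Lambda_j=x^2\vartheta^2-(\vartheta-j)(\vartheta+j-2)=\Lambda_0+j(j-2).$$
We have $\Box_zp^a=a^2sp^{a-2}$. Also, (3.2) holds for $\Box_z$ and $s$, with $2$ in place of $4$. Therefore
$$s\,\Box_zx^a=a^2x^{a+2}-a(a-2)x^a ,$$
so $s\,\Box_z=\Lambda_0$ on functions of $x$. The same identity then gives $\Box_z(s^{-j}h)=s^{-j-1}\Lambda_jh$.

Write formally $\Lambda_0=\sigma(2-\sigma)$, so that $\Lambda_j=(j-\sigma)(j+\sigma-2)$. With $(a)_i=a(a+1)\cdots(a+i-1)$, we obtain
$$\Box_z^ih=s^{-i}(-\sigma)_i(\sigma-2)_i\,h .$$
From $\Box_w(\tau^mH_l)=m(m+1+2l)\tau^{m-1}H_l$ we obtain
$$\Box_w^i(\tau^{1-l}H_l)=(l-1)_i(-l-2)_i\,\tau^{1-l-i}H_l .$$

The Pfaff–Saalschütz identity can be written as
$$\sum_{i=0}^n\binom ni(-1)^{n-i}(a_1)_i(a_2)_i(a_3)_{n-i}(a_4)_{n-i}=(a_1+a_3)_n(a_2+a_3)_n$$
whenever $a_1+a_2+a_3+a_4=1-n$. Expand $(\Box_z-\Box_w)^6$, set $s=\tau$, and apply this identity with $n=6$ and parameters $(-\sigma,\sigma-2,l-1,-l-2)$. The result is
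$$\Box^6F=\tau^{-5-l}H_l\;\Lambda_{l+4}\Lambda_{l+3}\cdots\Lambda_{l-1}h .\tag{3.3}$$

*Step 2: the factors.* Let $\mathcal C_j=x^jC^\infty[0,1]$. Then $\Lambda_j\mathcal C_j\subset\mathcal C_{j+1}$.

For $j\ge1$, $\Lambda_j$ is injective on $\mathcal C_j$. Indeed, its indicial roots at $0$ are $j$ and $2-j\le j$. So a solution in $\mathcal C_j$ is a multiple of
$$x^j\,{}_2F_1(j/2,j/2;j;x^2),$$
and this function is unbounded as $x\to1$.

If $\Lambda_0h=0$, then $\vartheta h$ is a multiple of $x^2/(1-x^2)$. So the kernel of $\Lambda_0$ on $\mathcal C_0$ consists of the constants.

Finally, $\Lambda_{-1}$ is injective on $\mathcal C_{-1}$. The coefficients of a solution $h\sim\sum_{m\ge-1}h_mx^m$ satisfy
$$(m+1)(m-3)h_m=(m-2)^2h_{m-2}.$$
Taking $m=3$ and then $m=1$ gives $h_1=h_{-1}=0$. Taking $m=0,2$ gives $h_0=h_2=0$. Hence $h\in\mathcal C_3$. Since $\Lambda_{-1}=\Lambda_3$, we get $h=0$.

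*Step 3: conclusion.* Suppose (3.3) vanishes, and recall that $h\in\mathcal C_{l-1}$. Remove the injective factors from the left, one at a time.

- If $l\ge2$, then $h=0$.
- If $l=1$, then $h$ is constant. So $f$ is a multiple of $|W_1|^2-|W_2|^2$.
- If $l=0$, then $\Lambda_{-1}h$ is constant. Since $\Lambda_{-1}1=3$ and $\Lambda_{-1}$ is injective, $h$ is constant. So $f$ is a multiple of $x=|W_1|^2+|W_2|^2$. ∎

### 3.4. Solving the equation

Write $\Sigma=\mathbb H/\Gamma$ and $X=\Xi/\Gamma$. The coordinate $\zeta_1$ induces a holomorphic disc bundle $\pi:X\to\Sigma$.

Let $L$ be a line bundle on $\Sigma$ of degree $d\in\{0,1\}$, with a Hermitian metric of constant curvature. Its pullback to $\mathbb H$ has a holomorphic frame of squared norm $y^b$, where
$$b=\frac d{g-1}.$$
Indeed, the Chern form of the metric $y^b$ is $b/4\pi$ times the hyperbolic area form, and $\Sigma$ has area $4\pi(g-1)$.

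The total space $Y$ of $\pi^*(L\oplus L^{-1})$ is therefore the quotient of $\Xi\times\mathbb C^2$ by a lift of $\Gamma$ to $G_b$. The form $\nu$ and the vector fields $E_j=w_j\partial_{w_j}$ descend to $Y$. If $f$ is invariant, $M(b,f)$ descends to a compact hypersurface in $Y$.

Apply (F3) to $E_1$ and $E_2$. The integrands are $G_b$-invariant, so each integral is the area of $\Sigma$ times an integral over $S^5$. For smooth invariant $f$, with $(b,f)$ small, this gives
$$\int_{S^5}\Phi(b,f)\,\mu_j(b,f)=0\quad(j=1,2),\qquad\text{if }b=0\text{ or }b=\tfrac1{g-1}.\tag{3.4}$$
Here $\mu_j(b,f)$ is the signed density $-(\operatorname{Re}E_j)u\cdot|d^cu\wedge(dd^cu)^3|$ divided by the hyperbolic area density. It is defined for all small $(b,f)$ and depends continuously on $b$ and the $2$-jet of $f$. Since $u_0=x-|w|^2$,
$$\mu_j(0,0)=|W_j|^2\mu$$
for a positive density $\mu$ independent of $j$.

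Differentiating (3.4) in $f$ at $(0,0)$ shows that the range of $P$ is orthogonal to $\mathcal K$ in $L^2(\mu)$. By Lemma 3.2 and Proposition 3.3, the range has codimension two. So $\mathcal K$ is a complement to it.

Let $\mathcal K^\perp\subset C^{12,\alpha}_{\rm inv}$ be the orthogonal complement of $\mathcal K$. The map
$$\mathcal K^\perp\times\mathcal K\to C^{0,\alpha}_{\rm inv},\qquad(f,\kappa)\mapsto Pf-\kappa$$
is then an isomorphism. For all small real $b$, the implicit function theorem gives $f_b\in\mathcal K^\perp$ and $\kappa_b\in\mathcal K$, tending to zero with $b$, such that
$$\Phi(b,f_b)=\kappa_b .$$

Being invariant, $f_b$ also solves $\Phi(b,f)+\sum V_j^{12}f=\kappa_b$. By Lemma 3.2, this analytic equation is elliptic at $f_b$ for small $b$. Hence $f_b$ is real-analytic [Mo].

Now take $b=1/(g-1)$ with $g$ large. The matrix $\big(\int|W_i|^2\mu_j(b,f_b)\big)_{i,j=1,2}$ is close to a positive definite Gram matrix, so it is invertible. Then (3.4) forces $\kappa_b=0$. Thus **$M(b,f_b)$ is obstruction flat**. The required lower bound on $g$ does not depend on $\Sigma$, because $\Phi$ and $\mu_j$ do not.

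### 3.5. The solution is not spherical

**Lemma 3.4.** *If $b\ne0$, then $M=M(b,f_b)$ has no spherical open subset.*

*Proof.* The Chern–Moser tensor is real-analytic and $M$ is connected. So it suffices to show that $M$ is not spherical near a point $q$ with $w=0$. Suppose that it is.

The holomorphic vector fields
$$X_n=\zeta_1^n\partial_{\zeta_1}+\zeta_2^n\partial_{\zeta_2}-\tfrac b2\,n\zeta_1^{n-1}(E_1-E_2),\qquad n=0,1,2,$$
span a copy of $\mathfrak{sl}_2(\mathbb C)$ and commute with $E_1,E_2$. The real parts of $X_n$ and $iE_j$ are tangent to $M$.

A local CR equivalence with the sphere extends biholomorphically, and local automorphisms of the sphere are projective. So these vector fields become elements of $\mathfrak{sl}_5(\mathbb C)$. The torus generated by $iE_1,iE_2$ becomes a compact subgroup of $PU(4,1)$. After conjugation, it acts linearly and diagonally on $\mathbb C^4$.

The weights of this linear action can be read from its derivative at the fixed point $q$. They are $0,0,(1,0),(0,1)$. So in suitable homogeneous coordinates $Z_0,\dots,Z_4$ we have $E_1=Z_3\partial_{Z_3}$ and $E_2=Z_4\partial_{Z_4}$.

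The derived algebra of the centralizer of $E_1,E_2$ is the $\mathfrak{sl}_3$ acting on $Z_0,Z_1,Z_2$. It contains the $X_n$. Hence $V=Z_3\partial_{Z_4}$ is a nonzero holomorphic germ at $q$ with
$$[X_n,V]=0,\qquad[E_1,V]=V,\qquad[E_2,V]=-V .$$

Expand $V$ in powers of $w$ in the original coordinates. The last two relations force $V=h(\zeta)\,w_1\partial_{w_2}$. The first then becomes
$$\zeta_1^n\partial_{\zeta_1}h+\zeta_2^n\partial_{\zeta_2}h=bn\zeta_1^{n-1}h .$$
The cases $n=0,1$ give $h=c(\zeta_1-\zeta_2)^b$ with $c\ne0$. The case $n=2$ gives $b(\zeta_2-\zeta_1)=0$, a contradiction. ∎

### 3.6. Embedding in Euclidean space

Let $D\Subset Y$ be the neighbourhood of $\{W=0\}$ bounded by the quotient of $M(b,f_b)$. It is a ball bundle over $\Sigma$.

By (3.1), $-\log(1+x)$ is a strictly plurisubharmonic exhaustion of $X$. So $X$ is a Stein surface. Every Stein surface embeds properly and holomorphically in $\mathbb C^4$ [EG]. Fix such an embedding, with normal bundle $\mathcal N$.

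The form $(\zeta_1-\zeta_2)^{-2}d\zeta_1\wedge d\zeta_2$ trivializes the canonical bundle of $X$. Therefore
$$c_1(\mathcal N)=0=c_1\big(\pi^*(L\oplus L^{-1})\big).$$
Since $X$ is homotopy equivalent to $\Sigma$, complex vector bundles on $X$ are classified topologically by rank and $c_1$. By the Oka–Grauert principle, topologically isomorphic holomorphic vector bundles on a Stein manifold are holomorphically isomorphic [Fo]. Hence $Y\cong\mathcal N$.

By the Docquier–Grauert tubular neighbourhood theorem [Fo], a neighbourhood of the zero section of $\mathcal N$ is biholomorphic to an open subset of $\mathbb C^4$. Multiplying the fibres by a small constant moves the compact set $\overline D$ into this neighbourhood. Its image is the closure of a bounded domain $\Omega\subset\mathbb C^4$. By §3.4, Lemma 3.4 and (F1), this proves Theorem A for $N=4$.

For $N>4$, let $u$ be the Cheng–Yau solution of $\Omega$, and set
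$$\Omega_N=\{(z,v)\in\Omega\times\mathbb C^{N-4}:|v|^2<u(z)\}.$$
This domain is bounded and retracts onto $\Omega$. The function $u-|v|^2$ is a smooth defining function for it, and row operations give $J(u-|v|^2)=J(u)=1$. Moreover,
$$-\log(u-|v|^2)=-\log u-\log\big(1-e^{\log|v|^2-\log u}\big)$$
is plurisubharmonic. So $\Omega_N$ is pseudoconvex, and strictly so because $J\neq0$ on its boundary. By (F1), its Cheng–Yau solution is smooth up to the boundary.

Suppose $\partial\Omega_N$ were spherical near a point with $v=0$. The involution $v\mapsto-v$ would then be locally conjugate to a unitary involution of the sphere. Its fixed set $\partial\Omega$ would be locally a subsphere, contradicting Lemma 3.4. This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

### 4.1. Pseudohermitian formulas

Let $M$ be a compact strictly pseudoconvex CR three-manifold with contact form $\theta$ and Reeb field $T$. Let $Z$ be a local frame of $T^{1,0}M$ with $d\theta=i\theta^1\wedge\theta^{\bar1}$. Write $R$ and $A_{11}$ for the Tanaka–Webster curvature and torsion. Cartan's tensor and the obstruction function are
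$$Q_{11}=-\tfrac16\nabla_1\nabla_1R-\tfrac i2RA_{11}+\nabla_0A_{11}+\tfrac{2i}3\nabla_1\nabla_{\bar1}A_{11},\tag{4.1}$$
$$3\mathcal O=\nabla_{\bar1}\nabla_{\bar1}Q_{11}-iA_{\bar1\bar1}Q_{11}.\tag{4.2}$$
The function $\mathcal O$ is real, and $M$ is locally spherical if and only if $Q_{11}=0$. See [CL1] and [CE1, §3].

For a complex function $v$, let $X_v=vT+iv_{\bar1}Z-iv_1\bar Z$ be its contact vector field. It depends only on $v$ and $\theta$. The structure equations give
$$-i\,\theta^{\bar1}([X_v,Z])=\nabla_1\nabla_1v+iA_{11}v .\tag{4.3}$$

Let $\mathcal E^j$ denote the tensors with $j$ lower indices $1$. For $\varphi\in\mathcal E^2$ with $|\varphi|<1$, consider the CR structure with the same contact form and with unit frame
$$(1-|\varphi|^2)^{-1/2}(Z+\varphi\bar Z).$$
Let $\mathcal O(\varphi)$ be its obstruction function. Let $Q(\varphi)\in\mathcal E^2$ be its Cartan tensor in this frame, divided by $1-|\varphi|^2$. Put
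$$D_\varphi v=-i(\theta^{\bar1}-\varphi\theta^1)\big([X_v,Z+\varphi\bar Z]\big).$$
Integrating (4.2) by parts and using (4.3) for the deformed structure gives
$$3\langle\mathcal O(\varphi),v\rangle=\langle Q(\varphi),D_\varphi v\rangle ,\tag{4.4}$$
where the brackets are the Hermitian $L^2$ products for $\theta\wedge d\theta$. Note that $D_\varphi v$ is complex linear in $v$ and polynomial in $\varphi$ and its derivatives. It does not involve $\bar\varphi$.

### 4.2. The circle bundle

Put $r=(2g-2)/d$, so that $r>2$. Choose $L$ of degree $d$ such that
$$H^0(\Sigma,L^k)=0\qquad\text{for }1\le k\le r/2 .\tag{4.5}$$
This holds for generic $L$, since these powers have degree at most $g-1$.

Give $L$ a metric of constant curvature. Let $M$ be the unit circle bundle of $L^{-1}$, with the connection form as contact form. Then $T$ generates the circle action of period $2\pi$, and $A_{11}=0$, $R=-r$. By (4.1), $M$ is spherical. We use circle-invariant local frames.

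Say that a tensor has *mode* $k$ if $\nabla_0$ acts on it by $-ik$. The mode $k$ part of $\mathcal E^j$ is the space of sections of $K_\Sigma^j\otimes L^{-k}$. On it, $a=\nabla_{\bar1}:\mathcal E^j\to\mathcal E^{j-1}$ is the Cauchy–Riemann operator. Its adjoint is $a^*=-\nabla_1$, and the Ricci identity reads
$$aa^*-a^*a=jr-k .\tag{4.6}$$
We call the modes $0\le k\le r/2$ *low* and the modes $k>r/2$ *high*.

Differentiating the structure equations at $\varphi=0$ gives
$$\dot A_{11}=-\nabla_0\varphi,\qquad\dot R=-a^2\varphi-\overline{a^2\varphi}.$$
Substituting in (4.1), we find
$$Q'(0)\varphi=\mathcal A\varphi+\tfrac16a^{*2}\,\overline{a^2\varphi},\qquad3\,\mathcal O'(0)=a^2Q'(0).\tag{4.7}$$
Here $\mathcal A$ preserves modes. With $B=a^*a$ on $\mathcal E^2$, it is given on mode $k$ by
$$\mathcal A=\tfrac16a^{*2}a^2+\tfrac23kB+k^2-\tfrac12rk=\tfrac16(B+3k)(B+2k-r).\tag{4.8}$$
The last step uses $a^{*2}a^2=B^2-(r-k)B$, which follows from (4.6).

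Let $S^m$ be the Folland–Stein space of tensors with $m$ horizontal derivatives in $L^2$. We use the following standard facts [FS, CL2]. For $m\ge3$, $S^m$ embeds in $C^0$ and is closed under products. For even $m$, its norm is equivalent to $\|(1+\Delta_b)^{m/2}\cdot\|_{L^2}$, where $\Delta_b=aa^*+a^*a$.

Fix an even $m\ge10$. The expressions $Q(\varphi)$ and $\mathcal O(\varphi)$ are polynomials in $(1-|\varphi|^2)^{-1/2}$ and the horizontal derivatives of $\varphi,\bar\varphi$, up to orders $4$ and $6$ respectively. So near $0$ they define smooth maps $S^m\to S^{m-4}$ and $S^m\to S^{m-6}$.

**Lemma 4.1.**

1. *On tensors with only high modes, $\mathcal A:S^m\to S^{m-4}$ is an isomorphism.*
2. *On functions of a low mode $k$, $a^2\mathcal Aa^{*2}:S^{m+2}\to S^{m-6}$ is an isomorphism. For $k=0$ we restrict to real functions of mean zero.*
3. *There are nonzero $\varepsilon_\pm\in\mathcal E^2$ of mode one with $a^2\varepsilon_\pm=0$ and*
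$$\mathcal A\varepsilon_+=\tfrac{r+2}6\,\varepsilon_+,\qquad\mathcal A\varepsilon_-=-\tfrac{r-2}2\,\varepsilon_- .$$

*Proof.* (1) We have $B\ge0$ and $B+2r-k=aa^*\ge0$. Also $\Delta_b=2B+2r-k$. Hence the commuting operators $1+\Delta_b$, $B+3k$ and $B+2k-r$ are comparable, uniformly for integers $k>r/2$. Now use (4.8).

(2) Let $C=aa^*$ on functions. By (4.6),
$$Ba^{*2}=a^{*2}(C+r-k),\qquad a^2a^{*2}=C(C+r-k).$$
Therefore
$$6\,a^2\mathcal Aa^{*2}=C(C+k)(C+r-k)(C+r+2k).$$
This agrees with Takeuchi's factorization of $P_{1,1}$ [Ta, Theorem 1.1].

The operator $C$ is a nonnegative elliptic operator on $\Sigma$. For $k\ge1$, its kernel is the complex conjugate of $H^0(L^k)$, which vanishes by (4.5). For $k=0$, it is real and its kernel is the constants. This proves (2).

(3) Since $d\le g-2$, Riemann–Roch gives nonzero sections
$$\varepsilon_-\in H^0(K_\Sigma^2\otimes L^{-1}),\qquad\psi\in H^0(K_\Sigma\otimes L^{-1}).$$
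Then $a\varepsilon_-=0$, so $B\varepsilon_-=0$. Put $\varepsilon_+=a^*\psi$. By (4.6), $a\varepsilon_+=(r-1)\psi\ne0$. Hence $a^2\varepsilon_+=0$ and $B\varepsilon_+=(r-1)\varepsilon_+$. Apply (4.8) with $k=1$. ∎

### 4.3. Making the obstruction constant

Let $\varepsilon$ lie in the real plane spanned by $\varepsilon_\pm$. We look for
$$\varphi=\varepsilon+a^{*2}f+\eta .$$
Here $f\in S^{m+2}$ has only low modes, with its zero mode real and of mean zero. The tensor $\eta\in S^m$ has only high modes.

Let $\Pi_{\rm low}$ be projection to the low modes followed by subtraction of the mean. Let $\Pi_{\rm high}$ be projection to the high modes. Consider the system
$$\Pi_{\rm low}\,\mathcal O(\varphi)=0,\qquad\Pi_{\rm high}\,Q(\varphi)=0.\tag{4.9}$$

We compute its derivative at the origin using (4.7). The conjugate term there has only modes $k\le0$. On mode zero it doubles $\mathcal A\varphi$, because $a^2a^{*2}$ is real on that mode. By Lemma 4.1(1) and (2), the derivative in $(f,\eta)$ is therefore an isomorphism. By Lemma 4.1(3), the derivative in $\varepsilon$ is zero.

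The implicit function theorem gives solutions of (4.9), depending smoothly on small $\varepsilon$, with
$$\varphi_\varepsilon=\varepsilon+O(|\varepsilon|^2)\quad\text{in }S^m.\tag{4.10}$$

**Lemma 4.2.** *For small $\varepsilon$, $\varphi_\varepsilon$ is $C^\infty$.*

*Proof.* Fix $\varepsilon$, and write (4.9) as $\mathcal F(U)=0$ with $U=(f,\eta)$. The derivative of $\mathcal F$ at the solution is invertible.

Choose real circle-invariant functions $v_1,\dots,v_n$ such that the $X_{v_i}$ span $TM$ everywhere. For $t\in\mathbb R^n$, let $\Psi_t$ be the time one flow of $\sum t_iX_{v_i}$, lifted to $\mathcal E^2$ by parallel transport. It preserves $\theta$ and commutes with the circle action. Hence $\Psi_t^*$ acts strongly continuously on our Banach spaces and commutes with both projections.

The map $\mathcal F_t=\Psi_t^*\circ\mathcal F\circ(\Psi_t^*)^{-1}$ consists of the same projections applied to differential expressions of the same horizontal orders. The coefficients of these expressions are smooth in $t$. So $\mathcal F_t(U')$ is jointly smooth in $(t,U')$.

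Since $\mathcal F_t(\Psi_t^*U)=0$, uniqueness in the implicit function theorem shows that $t\mapsto\Psi_t^*U$ is smooth near $t=0$, in particular as a map into $C^0$. For each $q\in M$, the map $t\mapsto\Psi_t(q)$ is a submersion at $0$. Evaluating at $q$ shows that $U$ is smooth near $q$. ∎

**Lemma 4.3.** *The function $\mathcal O(\varphi_\varepsilon)$ is constant.*

*Proof.* Let $v$ have a high mode $k$. The tensor $\varphi=\varphi_\varepsilon$ has only nonnegative modes, and $D_\varphi$ does not involve $\bar\varphi$. So $D_\varphi v$ has only modes $\ge k$. By (4.4) and (4.9), $\langle\mathcal O(\varphi),v\rangle=0$.

Thus the high modes of $\mathcal O(\varphi)$ vanish. By (4.9), its positive low modes vanish and its zero mode is constant. Its negative modes vanish because it is real. ∎

### 4.4. Making the constant zero

By (4.7) and (4.10),
$$Q(\varphi_\varepsilon)=\mathcal A\varepsilon+O(|\varepsilon|^2),\qquad D_{\varphi_\varepsilon}1=-i\nabla_0\varphi_\varepsilon=-\varepsilon+O(|\varepsilon|^2).$$
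Taking $v=1$ in (4.4) gives
$$3\int_M\mathcal O(\varphi_\varepsilon)\,\theta\wedge d\theta=-\langle\mathcal A\varepsilon,\varepsilon\rangle+O(|\varepsilon|^3).$$

Let $\varepsilon=\delta(\varepsilon_+\cos t+\varepsilon_-\sin t)$ with $\delta>0$ small. By Lemma 4.1(3) and $r>2$, the integral has opposite signs at $t=0$ and $t=\pi/2$. So it vanishes for some intermediate $t$. For that $\varepsilon$, Lemma 4.3 gives $\mathcal O(\varphi_\varepsilon)\equiv0$.

Since $\mathcal A$ is invertible on the span of $\varepsilon_\pm$, we have $Q(\varphi_\varepsilon)\ne0$ for small $\delta$. The structure is therefore not locally spherical. As $m$ is arbitrarily large and $\delta$ arbitrarily small, such structures accumulate at the standard one in $C^\infty$.

It remains to prove embeddability, which we do as in [Bl, Ep]. Take local coordinates $(z,w)$ on $L^{-1}$, with squared norm $h(z)|w|^2$. Extend $Z$ to the total space as
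$$Z=\lambda(z)\big(\partial_z-(\partial_z\log h)\,w\partial_w\big).$$
Since $\varphi$ has only nonnegative modes, $\bar\varphi$ extends smoothly to the closed disc bundle, holomorphically in $w$. The extension has modulus less than one, by the maximum principle.

The bracket of $\partial_{\bar w}$ and $\bar Z+\bar\varphi Z$ is a multiple of $\partial_{\bar w}$. So these two fields span the $(0,1)$-bundle of an integrable complex structure on the closed disc bundle. Our CR manifold is its strictly pseudoconvex boundary, and such boundaries are embeddable [Ko]. This proves Theorem B. ∎

## 5. Proof of Theorem C

Fefferman's surface measure is $d^cu\wedge(dd^cu)^{N-1}$, up to a constant, with $u$ as in (2.1).

For $\gamma\in SL(2,\mathbb C)$, let $e^{\pm s}$, with $s\ge0$, be the eigenvalues of $\gamma^*\gamma$. For $r>0$, put
$$D_r=\{s<r\}=\{\operatorname{tr}\gamma^*\gamma<2\cosh r\}.$$
This is a strictly pseudoconvex domain diffeomorphic to $S^3\times\mathbb R^3$, with boundary $S^3\times S^2$. The boundary is not locally spherical. Otherwise, being compact and simply connected, it would cover $S^5$ by its developing map.

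Use the bi-invariant holomorphic volume form on $SL(2,\mathbb C)$. The group $SU(2)\times SU(2)$ acts transitively on $\partial D_r$, so Fefferman's measure is the invariant one.

Let $\pi_n$ be the irreducible representation of dimension $n$, written in an $SU(2)$-orthonormal basis. Then
$$\sum_{i,j}|\pi_n(\gamma)_{ij}|^2=\frac{\sinh ns}{\sinh s}.$$
By Peter–Weyl and Schur orthogonality, the entries of the $\pi_n$ form an orthogonal basis of the Hardy space. Their squared norms are a fixed constant times $n^{-2}\sinh nr/\sinh r$.

With $q=e^{s-r}$, the Szegő kernel on the diagonal is therefore
$$\frac c{\sinh s}\sum_{n\ge1}n^2\,\frac{\sinh ns}{\sinh nr}=\frac c{\sinh s}\cdot\frac{q(1+q)}{(1-q)^3}+(\text{analytic near }s=r).$$
The remainder is analytic because $\sinh ns/\sinh nr-q^n$ decays exponentially in $n$, uniformly for complex $s$ near $r$. So there is no logarithmic term.

Haar measure has radial part $\sinh^2s\,ds$. For $n\ge2$, the squared Bergman norms of the entries are therefore proportional to
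$$\frac1{n^2}\int_0^r\sinh ns\,\sinh s\,ds=\frac{n\cosh nr\sinh r-\sinh nr\cosh r}{n^2(n^2-1)} .$$
With $\lambda=\coth r>1$, the Bergman kernel is, modulo analytic functions,
$$\frac{c'}{\sinh s}\sum_{n>\lambda}\frac{n^2(n^2-1)}{n-\lambda}\,q^n .$$
Division by $n-\lambda$ leaves the nonzero remainder $\lambda^2(\lambda^2-1)$. This produces a logarithmic term.

Finally, $SU(2)=S^3$ has a real-analytic totally real embedding in $\mathbb C^3$ [AR]. For small $r$, it extends to a biholomorphism from a neighbourhood of $\overline{D_r}$ onto an open subset of $\mathbb C^3$. Let $\mathcal J$ be its Jacobian. Fefferman's measure changes by the factor $|\mathcal J^{3/4}|^2$, and $\mathcal J^{3/4}$ is single-valued because $\overline{D_r}$ is simply connected. So both kernels are only multiplied by positive real-analytic functions. The image of $D_r$ is the required domain. ∎
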